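\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\def\Z{{\mathbb Z}}\def\C{{\mathbb C}}\def\R{{\mathbb R}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\bk}{\mathbf k}
\newcommand{\mcA}{\mathcal A}
\newcommand{\mcL}{\mathcal L}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\begin{document}

\title{Link invariants satisfying skein relations of high degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a skein relation of sufficiently high degree on two parallel strands is never complete. Whatever its coefficients, the values of a solution can be prescribed freely on infinitely many hyperbolic knots. The corresponding tower of Hecke algebras therefore carries an infinite dimensional space of Markov traces. The method is a diamond lemma governed by hyperbolic volume. It rests on a Dehn filling theorem whose constants do not depend on the number of cusps.
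\end{abstract}

\maketitle

\section{Introduction}

\subsection{Preliminaries}

All links are oriented and lie in $S^3$. A \emph{twisting disc} for a link $L$ is an embedded disc $D$ whose interior meets $L$ transversely in two points of the same sign, and whose boundary misses $L$. Let $L(D,k)$ be the link obtained by inserting $k$ half twists along $D$. A polynomial $P(x)=a_0+a_1x+\dots+a_dx^d\in\C[x]$ with $a_0a_d\ne0$ defines the skein relation
\begin{equation}\label{skein}
\sum_{j=0}^d a_j\,I\big(L(D,j)\big)=0\qquad\text{for all $L$ and $D$.}
\end{equation}
Every invariant coming from an R-matrix satisfies a relation of this form. A system of relations is \emph{complete} if a solution is determined by its value on the unknot.

For $d=2$ one finds the HOMFLYPT polynomial. If $p,q$ are two roots of $P$, counted with multiplicity, and $p+q\neq0$, then the specialization $H$ defined by $(x-p)(x-q)$ also solves \eqref{skein}. We normalize it to be $1$ on the unknot. Its value on the two-component unlink is $\delta=(1+pq)/(p+q)$. Such a pair of roots always exists when $d\ge3$.

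Bellingeri and Funar \cite{BF} looked for the next invariants in this hierarchy, by adding a three-strand relation to a cubic one. Their construction had a gap and was corrected by Orevkov \cite{Or}; see also \cite{CM}. A complete cubic system for the Links--Gould invariant is given in \cite{MW,GHK}. For special polynomials many solutions are known, for instance products of quantum invariants, or the invariants of twist moves studied in \cite{Pr,DP} when $P=x^d-1$. For general coefficients we know of no earlier solution, in any degree, other than linear combinations of the invariants $H$.

\subsection{The main result}

Let $D,D'$ be disjoint twisting discs whose boundaries cobound an annulus missing $L$ and the interiors of the discs. Inserting a positive half twist along $D$ and a negative one along $D'$ rotates the tangle between them by $\pi$. In this paper, \emph{mutation} means this particular Conway mutation.

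Fix a constant $\kappa>0$. Let $\mathcal K_d$ be the set of mutation classes containing a hyperbolic knot in whose complement no closed geodesic shorter than $\kappa/d$ bounds a twisting disc. Roughly speaking, these are the knots with no long twist region.

\begin{theorem}\label{main}
There are constants $d_0$ and $\kappa$ with the following property. Let $P$ have degree $d\geq d_0$, with $P(0)\neq0$, and let $H$ be as above. Then \emph{every} function $\mathcal K_d\to\C$ extends to a link invariant $I$ which satisfies \eqref{skein}, agrees with $H$ on graph links, and obeys
\[ I(L\#L')=I(L)I(L'),\qquad I(L\sqcup L')=\delta\, I(L)I(L'). \]
The set $\mathcal K_d$ is infinite, and each hyperbolic knot belongs to it when $d$ is large enough.
\end{theorem}

Here a graph link is one whose exterior has no hyperbolic piece.

\begin{corollary}\label{incomplete}
For $d\ge d_0$ the classes in $\mathcal K_d$ are linearly independent in the skein module of $S^3$ defined by \eqref{skein}. In particular, no solution of \eqref{skein} is determined by its values on finitely many links.
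\end{corollary}

The geometric input is the next theorem. The \emph{normalized length} $\Lambda(s)$ of a homology class $s$ on a cusp torus is its length divided by the square root of the area of the torus. Filling along $n$ times a primitive class gives an orbifold with a singular core of order $n$.

\begin{theorem}\label{fill}
There are constants $\Lambda_0,\ell_0,C$ such that the following hold for every complete orientable hyperbolic $3$-manifold $M$ of finite volume.
\begin{enumerate}
\item[(a)] Choose classes $s_i$ on any number of distinct cusps, with $\Lambda(s_i)\ge\Lambda_0$ for each $i$. Then the filling $M(s)$ is hyperbolic, its cores are geodesics, and
\[ C^{-1}\sum\Lambda(s_i)^{-2}\le \vol M-\vol M(s)\le C\sum\Lambda(s_i)^{-2}. \]
If $s_i$ is primitive, its core has length at most $C\Lambda(s_i)^{-2}$. On each unfilled cusp, the ratio of the lengths of two classes changes by a factor of at most $2$.
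\item[(b)] The complement of any set of closed geodesics of lengths $\ell_i\le\ell_0$ is hyperbolic, and their meridians satisfy $\Lambda^2\ge1/\ell_i$.
\end{enumerate}
\end{theorem}

\subsection{Properties of the invariants}

\begin{enumerate}
\item Two hyperbolic knots which are not mutants are separated by a solution of \eqref{skein}, for every $P$ of large enough degree. This applies to a non-invertible hyperbolic knot without Conway spheres and its reverse, which the quantum invariants of simple Lie algebras do not separate.
\item Mutants cannot be separated in general. If $P(x)$ and $P(-x)$ are coprime, then $x$ is a polynomial in $x^2$ modulo $P$. Full twists along $D$ and along $D'$ give the same link, so every solution of \eqref{skein} is then invariant under mutation.
\item If the minimal polynomial of an R-matrix has degree at least $d_0$, the resulting skein relation does not determine its invariant. The Jones polynomials of large colour are examples.
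\end{enumerate}

\subsection{Comments}

Theorem \ref{fill} extends the work of Hodgson and Kerckhoff \cite{HK2,HK3}, which requires the \emph{sum} $\sum\Lambda(s_i)^{-2}$ to be small. The effective estimates of Futer, Purcell and Schleimer \cite{FPS} have a similar hypothesis. Hamenst\"adt and J\"ackel \cite{HJ} allow many tubes under a sparsity condition. Neither hypothesis suits our purpose, because a link may have any number of long twist regions, placed arbitrarily. Our proof inserts a weight in the boundary inequality of Hodgson and Kerckhoff. It uses the pointwise inequality behind the inflexibility theorem of Brock and Bromberg \cite{BB}, and a shadow argument in the style of Basmajian \cite{Ba}.

We have not computed $d_0$, and the method says nothing about cubic relations.

\subsection{Hecke algebras of higher degree}

Let $b_1,\dots,b_{n-1}$ generate the braid group $B_n$, and set $H(P,n)=\C[B_n]/(P(b_i))$. A Markov trace with parameters $(z,\bar z)$ is a compatible family of traces $\mathcal T$ on these algebras such that $\mathcal T(xb_n)=z\mathcal T(x)$ and $\mathcal T(xb_n^{-1})=\bar z\mathcal T(x)$ for $x\in H(P,n)$.

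\begin{corollary}\label{traces}
Let $d\ge d_0$, and let $p,q$ be roots of $P$ with $p+q\ne0$. Let $z,\bar z$ be nonzero numbers satisfying $z+pq\,\bar z=p+q$. Then the Markov traces on $\bigcup_nH(P,n)$ with parameters $(z,\bar z)$ form a space of infinite dimension.
\end{corollary}

These are the parameters of the Ocneanu traces. For the quadratic polynomial $(x-p)(x-q)$ the same space has dimension one.

\subsection{Outline of the proof}

We use \eqref{skein} to shorten long twist regions, and assign values freely to the links which have none. As in the diamond lemma \cite{Be}, the process must terminate, and different reductions must agree.

A long twist region is detected by a short geodesic encircling it (section 3). The volume decreases, essentially, when the region is shortened. However, twisting one region disturbs the others slightly, so that volume alone does not order the reductions consistently. We correct this in two ways. In section 4 we define the \emph{level} of a link by drilling circles and subtracting a small reward for each twisting disc. In section 5 we define twisting numbers which are exactly independent of one another. Both steps need Theorem \ref{fill}, which is proved in section 2.

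\section{Dehn filling on many cusps}

In this section $C$ denotes a universal constant, which may change from line to line.

\subsection{Cone deformations}

Let $X$ be a closed orientable hyperbolic cone manifold, singular along a link $\Sigma=\bigcup\Sigma_j$, with cone angles $\alpha_j\in(0,2\pi]$ and lengths $\ell_j$. Put $\mcA_j=\alpha_j\ell_j$. The boundary $T_j$ of the tube of radius $r$ about $\Sigma_j$ has area $\mcA_j\sinh r\cosh r$.

Complex length defines an isomorphism $\mcL_j:H_1(T_j;\R)\to\C$. We call the resulting conformal structure the \emph{shape} of $\Sigma_j$. In this structure the meridian has $\Lambda^2=\alpha_j^2/\mcA_j$.

We use the following facts from \cite{HK1} and \cite[\S\S2--3]{HK2}; see \cite{FPS} for singular loci with several components.

\begin{enumerate}
\item[(H1)] The cone angles are local coordinates on the space of such structures. A path of structures extends to its endpoint if the volume stays bounded and $\Sigma$ keeps an embedded tube of radius bounded below. A component whose angle tends to $0$ becomes a cusp, and its shape tends to that of the cusp. Conversely, a complete structure is the endpoint of such a path, for any choice of meridians.

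\item[(H2)] A tangent vector to a path is represented by a harmonic form with real part $\eta$. On $X\setminus\Sigma$, the $2$-form $J=*D\eta\wedge\eta$ satisfies, with suitable orientation conventions,
\[ dJ=(|\eta|^2+|D\eta|^2)\,dv,\qquad |J|\le|\eta|\,|D\eta|. \]
In particular $dJ\ge2|J|\,dv$.

\item[(H3)] The variation of the complex length has the form
\[ \dot\mcL_j=-2u_j\mcL_j+2v_j\operatorname{Re}\mcL_j,\qquad u_j=-\frac{\dot\alpha_j}{2\alpha_j},\quad v_j\in\C. \]
Let $T_j$ bound an embedded tube of radius $r_j\ge3$, and orient it as the boundary of the complement. Then
\[ \int_{T_j}J\le\area(T_j)\,\big(Cu_j^2e^{-4r_j}-|v_j|^2\big). \]
\end{enumerate}

To obtain the last inequality from \cite[\S2]{HK2}, write the harmonic form near $\Sigma_j$ as $u_j\omega_m+v_j\omega_l+\omega_c$. The correction $\omega_c$ makes a nonpositive contribution and has no cross terms. Per unit area, the explicit standard forms contribute $O(u_j^2e^{-4r_j})$, a cross term $O(|u_jv_j|e^{-2r_j})$, and a term at most $-2|v_j|^2\tanh r_j$.

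\subsection{Tubes}

Let $V_j(\rho)$ be the tube about $\Sigma_j$ whose boundary has area $\rho$. Lifts are taken to the universal cover of $X\setminus\Sigma$.

\begin{lemma}\label{pack}
There is $\rho_1>0$ with the following property. If the tubes $V_j(\rho_1)$ have radii at least $3$, and their interiors are embedded and disjoint, then the closed tubes are embedded and disjoint.
\end{lemma}

\begin{proof}
Suppose that two lifts $V,V'$ are tangent at $x$. The stabilizer of $V$ contains a nontrivial element $g$ which moves $x$ by at most $2\sqrt{\rho_1}$. The tube $V'$ contains a unit ball tangent to $V$ at $x$. For small $\rho_1$ this ball overlaps its image under $g$, so $gV'=V'$. Then $V$ and $V'$ are tangent at the two nearby points $x$ and $gx$. This is impossible for strictly convex tubes in hyperbolic space.
\end{proof}

We also take $\rho_1$ so small that these tubes are embedded and disjoint in two initial situations: near a complete structure, and about sufficiently short geodesics of a nonsingular manifold \cite{Me}. By Lemma \ref{pack}, they remain so along any path on which the $\mcA_j$ stay small.

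Let $\rho_0$ be a much smaller constant, fixed below. From now on $V_j=V_j(\rho_0)$ and $T_j=\partial V_j$. We assume that the $V_j(\rho_1)$ are embedded and disjoint, and that the $\mcA_j$ are so small that the $V_j$ have radii at least $3$. Distinct lifts of the $V_j$ are then at distance at least $10$.

An \emph{orthogonal arc} is a geodesic segment whose interior misses all the $V_j$ and which meets $\bigcup T_j$ orthogonally at both ends.

\begin{lemma}\label{shadow}
For each $i$, the lengths $\ell$ of the orthogonal arcs starting on $T_i$ satisfy $\sum e^{-2\ell}\le C\rho_0$.
\end{lemma}

\begin{proof}
Lift $T_i$ to a Euclidean plane. Let $x,x'$ be the feet on this plane of two lifted arcs, of lengths $\ell\le\ell'$. Normal geodesics diverge at a rate at most $Ce^s$ at time $s$. So there is a universal $c_0>0$ such that, if $|x-x'|\le c_0e^{-\ell}$, the normal geodesics from $x$ and $x'$ stay within distance $1/4$ up to time $\ell+1$.

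At that time the first geodesic lies at depth $1$ in a lifted tube. Hence the second has entered the same tube. Since lifts are far apart, the second arc ends on it. Two nearby common perpendiculars to the same pair of tubes coincide, so $x=x'$.

It follows that the discs of radius $c_0e^{-\ell}/2$ about the feet of all the lifted arcs are disjoint. Now compare areas in $T_i$.
\end{proof}

We fix $\rho_0$ so that this sum is at most $1/2$.

\begin{proposition}\label{rate}
Under the above assumptions, $|v_i|\le C\max_j|u_j|\mcA_j$ for every $i$.
\end{proposition}

\begin{proof}
Collapse each tube to a point, and let $f$ be the distance from $V_i$ in the resulting metric. The function $f$ is $1$-Lipschitz and has a constant value $f_j$ on $V_j$, with $f_i=0$. A shortest path from $V_i$ to $V_j$ is a chain of orthogonal arcs. Summing over all chains and using Lemma \ref{shadow}, we get
\[ \sum_je^{-2f_j}\le\sum_{n\ge0}2^{-n}=2. \]

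Put $w=e^{-2f}$, so that $|dw|\le2w$. By (H2), $d(wJ)=w\,dJ+dw\wedge J$ is nonnegative. Apply Stokes' theorem on the complement of the tubes, and then (H3):
\[ 0\le\sum_je^{-2f_j}\int_{T_j}J\le\rho_0\sum_je^{-2f_j}\big(Cu_j^2\mcA_j^2-|v_j|^2\big). \]
Here we used $e^{-2r_j}\le C\mcA_j$, which holds because $\rho_0$ is fixed. Keeping only the negative term with $j=i$ gives the result.
\end{proof}

\subsection{Proof of Theorem \ref{fill}}

Suppose first that all cusps are to be filled, with $s_j$ equal to $n_j$ times a primitive class. Starting from the complete structure, deform with cone angles $\alpha_j=2\pi t/n_j$, where $t$ increases from $0$ to $1$.

As long as every shape has conformal distortion at most $2$ from its initial value, $\mcA_j$ is within a factor $2$ of $(2\pi t)^2\Lambda(s_j)^{-2}$. For large $\Lambda_0$ the assumptions of Proposition \ref{rate} then hold. Since $|u_j|=1/(2t)$, it gives $|v_i|\le Ct\Lambda_0^{-2}$. The term $-2u_i\mcL_i$ in (H3) does not change the shape. So the logarithm of the total distortion is at most $C\Lambda_0^{-2}$, which we make smaller than $\frac14\log2$. Thus the distortion never reaches $2$.

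The Schl\"afli formula gives $d\vol/dt=-\frac1{2t}\sum\mcA_j$. The volume is bounded and the tubes persist, so by (H1) the path reaches $t=1$. The estimates for lengths and volume follow.

If some cusps are to stay unfilled, first fill them along auxiliary slopes, so long that their contribution to the volume is negligible. Then decrease the auxiliary angles proportionally to $0$, keeping the other angles fixed. The same estimate applies, because $u_j=0$ on the fixed components. This proves (a).

For (b), fill the cusps of $M$ along very long slopes. This changes the given geodesics arbitrarily little. Regard these geodesics and the new cores as a singular locus with angles $2\pi t$, and decrease $t$ from $1$ to $0$. Initially the meridians have $\Lambda^2=2\pi/\ell_j$, which is large. The same estimate shows that the deformation exists and distorts the shapes by less than $2$. \qed

\section{Twisting discs}

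The \emph{pieces} of a $3$-manifold are those of its prime and JSJ decompositions. Its \emph{volume} is the total volume of the hyperbolic pieces, and similarly for orbifolds. Volume is proportional to the Gromov norm. It does not increase under Dehn filling, or when the order of a singular circle is replaced by a divisor \cite{Th,So}.

The \emph{standard} cusps of a hyperbolic manifold are those whose shortest translation has length $1$. They are embedded and disjoint.

\subsection{Systems of discs}

A \emph{system} for $L$ is a finite set $S$ of disjoint twisting discs. For $\bk\in\Z^S$, let $L_\bk$ be the link obtained by twisting along them. Let $E(L,S)$ be the exterior of $L\cup\partial S$, and $\vol(L,S)$ its volume.

The pair $(L,S)$ is \emph{prime} if it is not the unknot with the empty system, and no sphere missing $\partial S$ and meeting $L$ in at most two points decomposes it nontrivially. A curve on such a sphere cannot be parallel in a twisting disc to its boundary, which links $L$ twice. So the usual innermost curve argument provides decomposing spheres which miss the discs. Every pair is therefore a split and connected sum of prime pairs, compatibly with twisting.

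Each disc of $S$ gives an essential pair of pants in $E(L,S)$. After isotopy, it meets the JSJ tori in curves parallel to its boundary curves. It thus consists of a pair of pants lying in one piece, its \emph{core}, and of vertical annuli in Seifert pieces. A core in a Seifert piece is horizontal. A core in a hyperbolic piece is called a \emph{plate}. Let $n(S)$ be the number of isotopy classes of plates of $S$.

Suppose now that the pair is prime. Then there are no annuli at the two punctures. The third boundary curve of the core has a slope $\lambda$ on a boundary torus $T$ of its piece. Either $T$ is the boundary of a neighbourhood of $\partial D$, or beyond $T$ lies a Seifert piece with fibre $\lambda$ which has $\partial D$ as a boundary component. We call this Seifert piece the \emph{collar}.

Two regular fibres of the collar have linking number zero in $S^3$, since they are parallel copies of $\partial D$. Hence there are no exceptional fibres, and the collar is the product of a planar surface with a circle. The meridian of each circle of $\partial S$ in it meets the fibre once. When these circles are filled back, there are two possibilities.
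\begin{itemize}
\item The torus $T$ bounds a solid torus in the exterior of $L$, whose meridian $s$ meets $\lambda$ once. If the core is a plate, we call $T$ a \emph{circle cusp}. This includes the case without a collar.
\item The collar keeps at least two boundary components. We then say that $D$ is of \emph{tube type}. This includes the case where $\partial D$ is parallel to a component of $L$.
\end{itemize}
If $\vol(L,S)>0$, a disc with Seifert core is of tube type, since otherwise the core piece and the collar would fill the whole exterior.

For a circle cusp, regard $s$ and $\lambda$ as complex translations, and put $\tau=s/\lambda$, with $\operatorname{Im}\tau>0$. We choose the universal sign in $t=\pm2\operatorname{Re}\tau$ so that a positive half twist increases $t$.

\begin{lemma}\label{plates}
Let $(L,S)$ be prime.
\begin{enumerate}
\item Plates are isotopic to totally geodesic surfaces. Two distinct geodesic plates are disjoint if their boundary curves are parallel on every common cusp.
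\item We have $n(S)\le8\pi\vol(L,S)$. A circle cusp carries at most $4\pi\operatorname{Im}\tau$ plates, and $|\tau|\le\Lambda(s)^2\le4\pi|\tau|^2$.
\item The pair $(L_\bk,S)$ is prime, with the same volume and the same $n(S)$. A half twist along a disc ending on a circle cusp changes $t$ by $1$ on that cusp, and preserves $\operatorname{Im}\tau$. Twisting along any other disc leaves $\tau$ unchanged.
\end{enumerate}
\end{lemma}

\begin{proof}
The first assertion of (1) is Adams' theorem \cite{Ad}. Two geodesic plates intersect in simple geodesics. On a thrice-punctured sphere these are never closed, so they run into a cusp, where the boundary curves must cross.

A plate has area $2\pi$, so its boundary curves have length at most $2\pi$ on standard cusps. Cut along the plates and double. An annulus of width $w$ between consecutive curves $\lambda$ becomes a cusp with translations $\lambda$ and $2w$. Hence $2w/|\lambda|\ge1/(2\pi)$. So a cusp $T$ carries at most $4\pi\area(T)/|\lambda|^2$ such curves. For a circle cusp, $\area(T)/|\lambda|^2=\operatorname{Im}\tau$ and $\Lambda(s)^2=|\tau|^2/\operatorname{Im}\tau$. A standard cusp has $|\lambda|\ge1$ and volume $\area(T)/2$. This proves (2).

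A half twist cuts $E(L,S)$ along a disc and reglues it by a symmetry. On a geodesic plate this symmetry is an isometry \cite{Ad}, and it shears the torus $T$ by $\lambda/2$. Seifert pieces remain Seifert, and no meridian of $L$ becomes a fibre. This proves (3).
\end{proof}

\begin{lemma}\label{remove}
Let $(L,S)$ be prime, with positive volume.
\begin{enumerate}
\item Removing a disc which is not the only disc on a circle cusp gives a prime pair with the same hyperbolic pieces.
\item Removing all the discs on some circle cusps with $\Lambda(s)\ge\Lambda_0$ gives a prime pair whose hyperbolic pieces are the corresponding fillings.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1) the collar remains a product with at least two boundary components. In (2) we use Theorem \ref{fill}. In both cases the exterior is still a union of hyperbolic and Seifert pieces along incompressible tori. No meridian of $L$ is a fibre of a Seifert piece, so the pair is prime.
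\end{proof}

\subsection{Long circles}

A \emph{circle} of $L$ is an isotopy class $\gamma=\partial D$ such that $(L,\{D\})$ is prime and $\gamma$ is a circle cusp. Write $\tau(L,\gamma)$ for its parameter. The circle is \emph{$R$-long} if $|\tau(L,\gamma)|\ge R$.

Suppose that a set $A$ of circles has disjoint discs forming a prime pair, in which the members of $A$ are distinct circle cusps. We write $E(L,A)$ for the exterior and $\tau_A(L,\gamma)$ for the parameters.

\begin{lemma}\label{long}
There is a constant $R_0$ with the following properties.
\begin{enumerate}
\item If $B\subset A$ and $|\tau_A|\ge R_0$ on $A\setminus B$, then $|\tau_B|$ and $|\tau_A|$ agree within a factor $2$ on $B$. If $\gamma$ is $R_0$-long, then $L$ is prime and $\gamma$ is a geodesic of length at most $C/|\tau(L,\gamma)|$ in a hyperbolic piece.
\item A link has finitely many $R_0$-long circles. Any set $A$ of them has disjoint discs, and $|\tau_A(L,\gamma)|$ agrees with $|\tau(L,\gamma)|$ within a factor $2$.
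\item Let $S$ be a system forming a prime pair with $L$, whose circle cusps are $R_0$-long circles. After an isotopy of $S$, discs for any other $R_0$-long circles can be chosen disjoint from $S$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from Theorem \ref{fill}(a) and Lemmas \ref{plates} and \ref{remove}. For large $R_0$, Theorem \ref{fill}(b) shows that drilling a set $A$ of $R_0$-long circles leaves the pieces hyperbolic. Moreover the meridians of $A$ have normalized length at least $\Lambda_0$, and length greater than $18$ on standard cusps. Theorem \ref{fill}(a) now compares the parameters.

We claim that an essential planar surface $F$ with $|\chi(F)|\le2$, in a hyperbolic piece, can be isotoped off the circles which are still to be drilled. Minimize the number $m$ of intersection points. If $m>0$, the punctured surface is essential in the drilled piece. By \cite{Ag,La}, its boundary has total length at most $6(2+m)$. This gives $18m<6(2+m)$, a contradiction.

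So all the plates in (2) and (3) can be isotoped into the drilled pieces, where we make them geodesic. By Lemma \ref{plates}(1), it remains to compare their boundary slopes. The only possible conflict is on a component $K$ of $L$, when one plate has its curve $\lambda$ on $K$ and the disc of a circle $\gamma$ is punctured by $K$. The first plate gives a disc bounded by $K$ and missing $\gamma$, so $\operatorname{lk}(K,\gamma)=0$. But the punctures of a twisting disc have the same sign, so $\operatorname{lk}(K,\gamma)\neq0$. Thus there is no conflict. Finally, discs with Seifert core lie outside the hyperbolic pieces.
\end{proof}

\subsection{Mutation}

We use Ruberman's theorem \cite{Ru}: a Conway mutation preserves the volume of a link exterior, and takes hyperbolic links to hyperbolic links. Let $\Gamma(L)$ be the set of $R_0$-long circles of $L$.

\begin{lemma}\label{mut}
\begin{enumerate}
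\item A mutation preserves the number of split parts of a link, and its prime summands up to mutation.
\item Let $L'$ be obtained from a prime link $L$ by a mutation. There are a bijection $\Gamma(L)\to\Gamma(L')$ and choices of discs such that $L'_\bk$ is a mutant of $L_\bk$ for every $\bk$. Corresponding parameters $\tau_A(L_\bk,\gamma)$ are equal whenever they are defined.
\item Changing the discs of $\Gamma(L)$ changes $L_\bk$ only by mutations, and preserves these parameters.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The two discs of the mutation lie in the same prime summand of the pair which they form with $L$, so we may assume that this pair is prime. The Conway sphere then bounds two tangles without local knots, local links or split components. If one of them is rational, the mutation is an isotopy. Otherwise both tangles are prime, and so are both links \cite{Li,Na}.

(2) We may assume that the Conway sphere $F$ is essential. Its intersections with the hyperbolic pieces are essential planar surfaces with $|\chi|\le2$. By the claim in the previous proof, $F$ can be isotoped off $\Gamma(L)$.

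Irreducibility and primeness allow us to remove all curves of intersection with the discs, except those parallel to their boundaries. Shrinking each disc past the innermost such curve makes it disjoint from $F$. The mutation now commutes with twisting and drilling.

Apply Ruberman's theorem to the links obtained from $L_\bk\cup(A\setminus\gamma)$ by $m$ full twists along $\gamma$. By \cite{NZ}, their volumes are
\[ \vol E(L_\bk,A)-\frac{\pi^2\operatorname{Im}\tau}{|\tau\pm m|^2}+O(m^{-4}),\qquad\tau=\tau_A(L_\bk,\gamma). \]
This sequence determines $\tau$. If instead $\gamma$ were not a cusp of a hyperbolic piece, the sequence would be eventually constant. So the parameters agree for the mutant. We obtain an injection $\Gamma(L)\to\Gamma(L')$, and by symmetry it is a bijection.

(3) Two plates of the same circle are equal or disjoint, and they miss the plates of the other circles. Full twists along them agree, and half twists differ by a mutation. The argument of (2) applies to this mutation.
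\end{proof}

\section{The level of a link}

\subsection{Plates lost under filling}

Removing a disc from a system can make many other plates parallel, or move them into other summands. The next lemma shows that each such loss costs a definite amount of volume.

\begin{lemma}\label{lost}
There is a constant $c_1>0$ with the following property. Let $(L,S)$ be prime, with $n(S)=|S|$. Let $S'\subset S$, and let $(L_0,S_0)$ be a prime summand of $(L,S')$. Then
\[ \vol(L,S)-\vol(L_0,S_0)\ge c_1\big(|S'|-n(S_0)\big). \]
\end{lemma}

\begin{proof}
Put $E'=E(L,S')$. Within each split part, the summands are joined through \emph{composing pieces}. These are Seifert pieces fibred by the meridians of one component of $L$, and the vertical annuli at the punctures of the discs run through them. Let $Z\subset E'$ be the union of the hyperbolic pieces of the summand $(L_0,S_0)$. The JSJ graph of each split part is a tree. Hence a composing piece meets $Z$ along at most one torus, and a piece outside $Z$ is adjacent to at most one composing piece which meets $Z$.

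Cut $E'$ along the discs of $S'$. Then $Z$ falls into product regions between parallel plates, and a remainder $Z^*$. The composing pieces fall into \emph{sectors}. The discs cut $L$ into arcs, each of which gives a boundary annulus. Call an arc \emph{idle} if its annulus lies neither in $Z^*$ nor in a sector adjacent to $Z^*$.

\emph{Step 1: there are at least $(|S'|-n(S_0))/2$ idle arcs.}

Consider a disc whose core lies outside $Z$. If one of its punctures is not reached through a composing piece meeting $Z$, the arcs ending at that puncture are idle. Otherwise both punctures are reached from the same torus, through the same composing piece. The two vertical annuli separate that piece, and one side does not meet $Z$. An arc on that side, ending on the disc, is idle.

Consider next a product region between two plates in $Z$, and one of its two meridional annuli. This annulus may itself belong to an arc, which is then idle. Otherwise the vertical annuli issuing from its boundary cut off a part of a composing piece which does not meet $Z^*$. In both cases there is an idle arc ending on one of the two discs, on the side of the product region.

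We have found $|S'|-n(S_0)$ different ends of idle arcs, which proves the claim.

\emph{Step 2: doubling.}

Let $W$ and $W'$ be the doubles of $E(L,S)$ and $E'$ cut along $S'$. Then $W'$ is a Dehn filling of $W$, and $\vol W=2\vol(L,S)$. Each arc doubles to a boundary torus. Let $W(7)$ and $W'(7)$ be the orbifolds obtained by filling the tori of the idle arcs along $7$ times the meridian $\mu$.

In $W$ these tori are cusps of hyperbolic pieces, and $\mu$ has length at most $2\pi$ on the standard cusp. On each of them choose a multiple of $7\mu$ whose normalized length lies in $[\Lambda_0,\Lambda_0+50]$. By Theorem \ref{fill}(a), filling along these multiples lowers the volume by at least a universal $c>0$ for each idle arc. Monotonicity of volume gives
\[ \vol W'(7)\le\vol W(7)\le2\vol(L,S)-c\cdot\#\{\text{idle arcs}\}. \]

It remains to see that the double of $Z^*$, which has volume $2\vol(L_0,S_0)$, consists of hyperbolic pieces of $W'(7)$. In a doubled sector containing an idle arc, $\mu$ is the fibre. Up to orbifold connected sum, the filling removes this sector and fills its neighbours along $7\mu$. By the definition of idle arcs, all the pieces which get filled, directly or in this way, lie outside the double of $Z^*$.

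Each filled piece is either hyperbolic, or Seifert with a fibre different from $\mu$. In the first case the slope has length at least $7>2\pi$, so the filling is negatively curved \cite{BH}. In the second case it remains Seifert, and if its base becomes a disc, this disc has at least two cone points. In both cases the remaining boundary tori stay incompressible. Hence $\vol W'(7)\ge2\vol(L_0,S_0)$, and we may take $c_1=c/4$.
\end{proof}

\subsection{The definition of the level}

Put $R=4R_0$. A circle cusp is \emph{short} if $|\tau|\le2R$. By Lemma \ref{plates}, it then carries at most $8\pi R$ plates, and some multiple of its slope $s$ has normalized length in $[\Lambda_0,\Lambda_0+8R]$. By Theorem \ref{fill}(a) and monotonicity, filling a short cusp lowers the volume by at least a constant $c_2>0$. Fix
\[ 0<\varepsilon<\min\Big(\frac{c_1}2,\ \frac{c_2}{16\pi R},\ \frac1{16\pi}\Big). \]

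\begin{definition}
For a prime pair put $\Psi(L,S)=\vol(L,S)-\varepsilon\,n(S)$. The \emph{level} $\Phi(L)$ of a prime link is the minimum of $\Psi(L',S)$ over all prime pairs in which $L'$ lies in the mutation class of $L$. A pair attaining the minimum is \emph{optimal}.
\end{definition}

The values of $\Psi$ form a well-ordered set. Indeed, the volumes are well-ordered \cite{Th}, and a bound on $\Psi$ bounds $n(S)$ by Lemma \ref{plates}(2). So the minimum exists. Also $\Psi(L_\bk,S)=\Psi(L,S)$ for every $\bk$, by Lemma \ref{plates}(3).

\begin{proposition}\label{mono}
Let $(L,S)$ be prime. Every prime summand of $L$ has level at most $\Psi(L,S)$. If equality holds for some summand and $\vol(L,S)>0$, then $S$ has no short cusp. In that case $L$ is prime, and the circles of the circle cusps are $R$-long.
\end{proposition}

\begin{proof}
We use induction on $|S|$. If the volume is zero, the summands of $L$ are graph links and have level $0$. If the volume is positive and no cusp is short, Lemmas \ref{remove} and \ref{long} show that $L$ is prime and that its drilled circles are $R$-long. Then $\Phi(L)\le\Psi(L,S)$ by definition.

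Suppose that there is a short cusp. By Lemma \ref{remove}(1), we may discard discs until $n(S)=|S|$, without changing $\Psi$. Remove the discs on the short cusp to obtain $S'$. Let $(L_0,S_0)$ be any prime summand of $(L,S')$, and let $\Delta=\vol(L,S)-\vol(L_0,S_0)$. Then $\Delta\ge c_2$, and $\Delta\ge c_1(|S'|-n(S_0))$ by Lemma \ref{lost}. Therefore
\[ \Psi(L,S)-\Psi(L_0,S_0)\ge\Big(\frac\Delta2-8\pi R\varepsilon\Big)+\Big(\frac\Delta2-\varepsilon\big(|S'|-n(S_0)\big)\Big)>0. \]
Each prime summand of $L$ is a summand of some $L_0$. By induction, its level is strictly smaller than $\Psi(L,S)$.
\end{proof}

\begin{proposition}\label{forced}
There is a constant $R_1\geq R$ such that, if $(L,S)$ is optimal, every $R_1$-long circle of $L$ is a circle cusp of $S$.
\end{proposition}

\begin{proof}
Let $\gamma$ be $R_1$-long. Then $L$ has positive volume, and so does $(L,S)$. By Proposition \ref{mono}, the circle cusps of $S$ form a set $A$ of $R$-long circles. Suppose that $\gamma\notin A$.

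By Lemma \ref{long}(3), we can add to $S$ a disc bounded by $\gamma$. This adds a new plate, and the old plates remain distinct. Since $|\tau_{A\cup\gamma}(L,\gamma)|\ge R_1/2$, Theorem \ref{fill}(a) shows that the volume increases by at most $2C/R_1$. For large $R_1$ this is less than $\varepsilon$, which contradicts optimality.
\end{proof}

\section{The existence of the invariants}

\subsection{Twisting numbers}

Let $L$ be prime, and choose disjoint discs for $\Gamma(L)$. A \emph{step} changes one coordinate $k_\gamma$ of $L_\bk$, by any amount, subject to the condition that $\gamma$ is $R$-long both before and after. A link $L_\bk$ is \emph{reachable} if it is joined to $L$ by steps. Let $\hat\Gamma=\hat\Gamma(L)$ be the set of circles of $\Gamma(L)$ which are $R$-long in some reachable link.

The next lemma says that the small disturbances caused by successive steps do not accumulate.

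\begin{lemma}\label{drift}
In every reachable link, all $R$-long circles belong to $\hat\Gamma$, and $|\tau_{\hat\Gamma}|\ge R/2$ on $\hat\Gamma$.
\end{lemma}

\begin{proof}
Consider a path of steps starting at $L$. Let $A$ be a set of circles with disjoint discs, which contains the twisted circles, and each member of which is $R$-long at some time. We prove that $|\tau_A|\ge R/2$ at all times, by adding steps and circles one at a time.

Suppose that we add a step along $\gamma\in A$. The other parameters do not change. Since $\gamma$ is $R$-long after the step, Lemma \ref{long}(1) with $B=\{\gamma\}$ gives $|\tau_A(\gamma)|\ge R/2$.

Suppose that we add a circle $\gamma\notin A$ which is $R$-long at some time, and put $A'=A\cup\gamma$. At that time the members of $A$ are $R/4$-long, that is, $R_0$-long. By Lemma \ref{long}, $\gamma$ has a disc disjoint from the others, and $|\tau_{A'}(\gamma)|\ge R/2$. This disc persists along the whole path, and $\tau_{A'}(\gamma)$ is constant.

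Lemma \ref{long}(1) with $B=A$ now gives $|\tau_{A'}|\ge R_0$ on $A$, at all times. Hence $|\tau_{A'}(\gamma')|\ge R/2$ whenever $\gamma'\in A$ is $R$-long. But $\tau_{A'}(\gamma')$ changes only at steps along $\gamma'$, and $\gamma'$ is $R$-long at both ends of such a step. So this bound holds at all times.

It follows that all members of $A$ are $R_0$-long in $L$, so they lie in $\Gamma(L)$. Since steps are reversible, a single path can visit any finite set of reachable links. The lemma follows.
\end{proof}

For $\gamma\in\hat\Gamma$, the \emph{twisting number} $t(L,\gamma)$ is the value of $t=\pm2\operatorname{Re}\tau$ on the cusp $\gamma$ of $E(L,\hat\Gamma)$.

\begin{lemma}\label{inv}
\begin{enumerate}
\item The set $\hat\Gamma$ and the twisting numbers do not depend on the discs, and are preserved by mutation.
\item They are preserved by twisting along a disc $D$ for which $(L,\{D\})$ is prime, of positive volume and of tube type.
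\item A step of $k$ half twists along $\gamma$ preserves $\hat\Gamma$, adds $k$ to $t(L,\gamma)$, and preserves the other twisting numbers.
\end{enumerate}
\end{lemma}

\begin{proof}
The steps, the set $\hat\Gamma$ and the twisting numbers are determined by the parameters $\tau_A(L_\bk,\gamma)$. So (1) follows from Lemma \ref{mut}.

For (2), choose the discs of $\Gamma(L)$ disjoint from $D$, by Lemma \ref{long}(3). Drilling $\partial D$ changes no hyperbolic piece. Twisting along $D$ changes no parameter of a circle cusp, by Lemma \ref{plates}(3). As before, symmetry shows that the sets $\Gamma$ correspond bijectively.

For (3), Lemma \ref{drift} shows that all steps from either link are along circles of $\hat\Gamma$, and that these circles are $R_0$-long in both. So the two links have the same reachable links. Now apply Lemma \ref{plates}(3).
\end{proof}

\subsection{The reduction rules}

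Assume from now on that $d\ge8R_1$. Call the interval $[-d/2,d/2)$ the \emph{window}. A circle $\gamma\in\hat\Gamma(L)$ is \emph{active} if $t(L,\gamma)$ lies outside the window. An active circle has $|\tau_{\hat\Gamma}|\ge d/4$, so it is $d/8$-long, and in particular $R_1$-long.

The \emph{excess} $e(L)$ is the total number of unit shifts needed to bring all the twisting numbers into the window. A prime link is \emph{normal} if $e(L)=0$. These notions depend only on the mutation class.

We shall define $I$ on mutation classes of prime links, and extend it by the product formulas of Theorem \ref{main}, with value $1$ on the unknot. By Lemma \ref{mut}(1), the extension is invariant under mutation.

Write $L(\gamma,k)$ for the result of twisting along a disc of $\gamma$. To an active circle we attach the \emph{rule}
\begin{equation}\label{rule}
I(L)=\begin{cases}
-a_d^{-1}\displaystyle\sum_{j=0}^{d-1}a_j\,I\big(L(\gamma,j-d)\big)&\text{if }t(L,\gamma)\ge d/2,\\[4mm]
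-a_0^{-1}\displaystyle\sum_{j=1}^{d}a_j\,I\big(L(\gamma,j)\big)&\text{if }t(L,\gamma)<-d/2.
\end{cases}
\end{equation}
By Lemma \ref{mut}, the rule does not depend on the disc, and corresponding circles of mutant links give the same rule. We order prime links lexicographically by $(\Phi,e)$. This order is well-founded.

\begin{lemma}\label{down}
Every prime summand of a link on the right of \eqref{rule} strictly precedes $L$.
\end{lemma}

\begin{proof}
After mutation we may take an optimal pair $(L,S)$. By Proposition \ref{forced}, $\gamma$ is a circle cusp of $S$. Each link $L'$ on the right is some $L_\bk$, so $\Psi(L',S)=\Phi(L)$.

By Proposition \ref{mono}, either all its prime summands have smaller level, or $L'$ is prime and $\gamma$ is $R$-long in it. In the second case $\Phi(L')\le\Phi(L)$, and $L'$ is one step away from $L$. The number $t(L,\gamma)$ has moved towards the window without passing beyond it. So $e(L')<e(L)$ by Lemma \ref{inv}(3).
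\end{proof}

We can now define $I$. On normal classes of hyperbolic knots, choose its values arbitrarily. On all other normal classes put $I=H$, which is invariant under mutation. For each class which is not normal, choose one active circle and apply its rule. By Lemma \ref{down} this recursion is well defined.

\subsection{From the rules to the skein relation}

A \emph{family} is a sequence $L_k=L(D,k)$, $k\in\Z$. Relation \eqref{skein} says that $I(L_k)$ satisfies the recurrence given by $P$, in every family. Let $v$ be a level, or $\infty$. A family is \emph{below $v$} if all prime summands of all its members have level less than $v$.

\begin{lemma}\label{families}
Suppose that all the rules hold at all prime links of level less than $v$. Then the recurrence holds in every family below $v$.
\end{lemma}

\begin{proof}
The summands of $(L,\{D\})$ which do not contain $D$ contribute a constant factor. So we may assume that this pair is prime. There are three cases.

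\emph{(i) The volume is zero.} All summands of all members are graph links. They have no long circles, so $I=H$ on the family.

\emph{(ii) The circle $\gamma=\partial D$ is a circle cusp.} Choose $k_0$ so large that $\gamma$ is $R$-long in $L_{k_0}$, and put $t_k=t(L_{k_0},\gamma)+k-k_0$.

Suppose that $t_k$ lies outside the window. Drill $\hat\Gamma(L_{k_0})$ from $L_k$. Then $|\tau|\ge d/4$ on $\gamma$, and $|\tau|\ge R/2$ on the other circles. So $\gamma$ is $R$-long in $L_k$, which is therefore one step away from $L_{k_0}$. Hence $t(L_k,\gamma)=t_k$, and $\gamma$ is active in $L_k$.

For every $k$, either $t_{k+d}\ge d/2$ or $t_k<-d/2$. The rule at the corresponding end is exactly the relation among $L_k,\dots,L_{k+d}$.

\emph{(iii) The volume is positive and $D$ is of tube type.} All the members are prime. By Lemma \ref{inv}(2), they have the same twisting numbers. We argue by induction on the position of $L_0$ in our order.

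No member is a hyperbolic knot. Indeed, either $\partial D$ is parallel to one component and $D$ is punctured by others, or the exterior contains an essential torus. So if the members are normal, then $I=H$ on the family.

Otherwise they have a common active circle $\gamma$, with a disc disjoint from $D$. Its rule expresses the sequence $I(L_k)$ as a linear combination of the sequences $I(L_k(\gamma,j))$. By Lemma \ref{down}, these come from families below $v$. Pass to the prime summand containing $D$ in each of them. We obtain a family of type (i) or (ii), or a family of type (iii) whose member with $k=0$ precedes $L_0$. Each satisfies the recurrence.
\end{proof}

\subsection{Resolving the diamonds}

\begin{proposition}\label{diamond}
The invariant $I$ satisfies the rule of every active circle of every prime link.
\end{proposition}

\begin{proof}
We use induction on $(\Phi,e)$. Let $L$ have level $v$, and let $\gamma,\gamma'$ be two active circles. It suffices to show that their rules give the same value.

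After mutation, take an optimal pair $(L,S)$. By Proposition \ref{forced}, it contains discs for both circles. Let $L_{i,j}$ be the link with $i$ half twists along the first and $j$ along the second. Write the two rules as
\[ \sum_ix_i\,I(L_{i,0})\qquad\text{and}\qquad\sum_jy_j\,I(L_{0,j}). \]
We claim that, for each index $i$ occurring in the first sum,
\begin{equation}\label{row}
I(L_{i,0})=\sum_jy_j\,I(L_{i,j}).
\end{equation}

All the pairs $(L_{i,j},S)$ have $\Psi=v$. If the family $j\mapsto L_{i,j}$ is below $v$, then \eqref{row} follows from Lemma \ref{families} and the induction hypothesis.

Otherwise Proposition \ref{mono} shows that $(L_{i,j},S)$ has no short cusp for some $j$. The parameter of the cusp $\gamma$ depends only on $i$, that of $\gamma'$ depends only on $j$, and the others are constant. Since $(L_{0,0},S)$ has no short cusp, neither has $(L_{i,0},S)$. So $L_{i,0}$ is prime and one step away from $L$. By Lemma \ref{inv}(3), $\gamma'$ is active in it, with the same twisting number. By Lemma \ref{down}, it precedes $L$. Thus \eqref{row} is a rule which holds by induction.

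The first rule therefore gives $\sum_{i,j}x_iy_j\,I(L_{i,j})$. By symmetry, so does the second.
\end{proof}

Lemma \ref{families} with $v=\infty$ now shows that $I$ satisfies \eqref{skein}.

\section{The invariants}

\subsection{Proof of Theorem \ref{main}}

An active circle is $d/8$-long. By Lemma \ref{long}(1), it is a geodesic of length at most $8C/d$, and it bounds a twisting disc. Take $\kappa=9C$. Then every class in $\mathcal K_d$ is a normal class of hyperbolic knots, so the values of $I$ on $\mathcal K_d$ are arbitrary. The product formulas and the values on graph links hold by construction.

The closed geodesics in a given hyperbolic knot complement have lengths bounded below. So each hyperbolic knot belongs to $\mathcal K_d$ for large $d$.

It remains to make $\mathcal K_d$ infinite. For $n$ prime to $3$, let $K_n$ be the closure of $(b_1b_2^{-1})^n$. The braid $b_1b_2^{-1}$ is pseudo-Anosov, so its closure together with its axis is a hyperbolic link. Let $Q_n$ be the orbifold obtained from this link by filling the axis along $n$ times its meridian. The complement of $K_n$ is an $n$-fold cover of $Q_n$.

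By Thurston's Dehn filling theorem, there is $\ell>0$ such that, for large $n$, the orbifold $Q_n$ is hyperbolic and its core is its only primitive closed geodesic shorter than $\ell$. Hence the only such geodesic in the complement of $K_n$ is the braid axis. The axis links $K_n$ three times, so it bounds no twisting disc. The volumes of the $K_n$ tend to infinity, so these knots lie in infinitely many mutation classes. It suffices to take $d_0\ge\max(8R_1,\kappa/\ell)$. \qed

\subsection{Proof of the corollaries}

Every function on $\mathcal K_d$ extends to a solution of \eqref{skein}, that is, to a linear form on the skein module. This proves Corollary \ref{incomplete}.

For Corollary \ref{traces}, choose $\mu$ with $\mu^2=\bar z/z$. Apply Theorem \ref{main} to $P(x/\mu)$, with the roots $\mu p$ and $\mu q$. The relation between $z$ and $\bar z$ gives $\delta=1/(\mu z)$. Let $x\in B_n$ have exponent sum $w(x)$ and closure $\hat x$, and set
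\[ \mathcal T(x)=\delta^{\,1-n}\mu^{-w(x)}I(\hat x). \]
This formula is compatible with the inclusions $B_n\subset B_{n+1}$, because $I(L\sqcup\text{unknot})=\delta I(L)$. By \eqref{skein} it defines a trace on $H(P,n)$. It has the Markov property with parameters $1/(\mu\delta)=z$ and $\mu/\delta=\bar z$. Its values on braids representing the infinitely many classes of $\mathcal K_d$ are arbitrary. \qed

\end{document}
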